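\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\lle}{\preccurlyeq}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Ind}{Ind}
\def\sumstar{\mathop{\sum\nolimits^{\ast}}}

\begin{document}

\title{Symmetric cube $L$-functions of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove an asymptotic formula with a power saving for the first moment of symmetric cube $L$-functions of newforms of fixed weight and large cube-full level, both for central values and for central derivatives. In particular, in every even weight, including weight two, there are infinitely many newforms without complex multiplication whose symmetric cube has analytic rank zero, and infinitely many for which it has analytic rank one.
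\end{abstract}

\maketitle

\section{Introduction}

After the Hecke $L$-function itself, the symmetric cube is the first symmetric power $L$-function of a newform $f$ that is of symplectic type, and its behaviour at the central point is expected to govern algebraic cycles. If $f$ has weight two, then the order of vanishing of $L(s, \sym^3 f)$ at $s = 1/2$ is conjecturally the rank of a group of cycles on the triple product of a modular curve; see \cite{BST} for a numerical study and \cite{Wa} for results towards the Bloch--Kato conjecture. One would therefore like to know that this order is often as small as the root number permits. The standard route to such a statement is an asymptotic formula for the first moment in a family. For the symmetric cube this is delicate, because its Dirichlet series involves the Hecke eigenvalues $\lambda_f(n^3)$, whose arguments are sparse and much larger than the size of the family.

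Using the period criterion of Ginzburg, Jiang and Rallis \cite{GJR}, Hoffstein, Jung and Lee \cite{HJL} obtained non-vanishing for infinitely many Maa{\ss} forms over $\mathbb{Q}(\sqrt{-3})$. Over $\mathbb{Q}$, Huang and S\"odergren \cite{HS} recently evaluated the first moment for Maa{\ss} forms with large spectral parameter, and they also considered the central derivative for holomorphic forms. In these families it is the archimedean parameter that grows. In this article we keep the weight fixed, allowing weight two, and let the level grow. To our knowledge no moment of the central values has been evaluated in this aspect.

Let $k \geq 2$ be even, and let $q > 1$ be \emph{cube-full}, that is, $p^3 \mid q$ for every prime $p \mid q$. We denote by $\mathcal{F}_k(q)$ the set of newforms $f(z) = \sum_{n} \lambda_f(n) n^{(k-1)/2} e(nz)$, $\lambda_f(1) = 1$, of weight $k$, level $q$ and trivial character. It has $q^{1+o(1)}$ elements, and by \cite{HL, Iw} the harmonic weights satisfy
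\begin{equation}\label{omega}
\omega_f := \frac{\Gamma(k-1)}{(4\pi)^{k-1}} \Bigl( \int_{\Gamma_0(q)\backslash \mathfrak{h}} |f(z)|^2 y^k \frac{dx\, dy}{y^2} \Bigr)^{-1} = q^{-1+o(1)}.
\end{equation}
The archimedean factor of $L(s, \sym^3 f)$ is, up to a constant,
\begin{displaymath}
\gamma(s) = (2\pi)^{-2s}\, \Gamma\Bigl(s + \frac{k-1}{2}\Bigr) \Gamma\Bigl(s + \frac{3(k-1)}{2}\Bigr).
\end{displaymath}
A subscript $q$ on an Euler product means that the primes dividing $q$ are omitted, and we put $C(q) = 2 \zeta_q(2) \phi(q)/q$. Our main result is as follows.

\begin{theorem}\label{MainTheorem}
Let $k \geq 2$ be even, and let $q > 1$ be a cube-full integer coprime to $6$. Put $\delta = 1/12$ if $k \geq 4$ and $\delta = 1/66$ if $k = 2$. If $q \equiv 2 \pmod 3$, then
\begin{equation}\label{thm0}
\sum_{f \in \mathcal{F}_k(q)} \omega_f L(1/2, \sym^3 f) = C(q) + O_{k, \varepsilon}(q^{-\delta + \varepsilon}).
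\end{equation}
If $q \equiv 1 \pmod 3$, then $L(1/2, \sym^3 f) = 0$ for all $f \in \mathcal{F}_k(q)$, and
\begin{equation}\label{thm1}
\sum_{f \in \mathcal{F}_k(q)} \omega_f L'(1/2, \sym^3 f) = C(q) \Bigl( \log q + \frac{\gamma'}{\gamma}\Bigl(\frac12\Bigr) + 4\frac{\zeta_q'}{\zeta_q}(2) \Bigr) + O_{k, \varepsilon}(q^{-\delta + \varepsilon}).
\end{equation}
\end{theorem}

The result is uniform in the factorization of $q$. It covers the depth aspect $q = p^{\nu}$, $\nu \rightarrow \infty$, as well as the cubes of large primes. The residue of $q$ modulo $3$ enters through the root number, which turns out to be constant on $\mathcal{F}_k(q)$. We have not tried to optimize $\delta$.

Every $L$-function in our family has conductor $q^2$, so by the convexity bound its value and its derivative at $1/2$ are $O(q^{1/2+\varepsilon})$. Together with \eqref{omega}, this gives the following.

\begin{cor}\label{coro}
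Let $k$ and $q$ be as in Theorem~\ref{MainTheorem}, with $q$ large in terms of $k$. There are $\gg_{k, \varepsilon} q^{1/2 - \varepsilon}$ forms $f \in \mathcal{F}_k(q)$ such that
\begin{displaymath}
\operatorname*{ord}_{s = 1/2} L(s, \sym^3 f) = \begin{cases} 0, & q \equiv 2 \pmod 3,\\ 1, & q \equiv 1 \pmod 3. \end{cases}
\end{displaymath}
\end{cor}

No newform of level $5^{\nu}$ has complex multiplication, since every imaginary quadratic field ramifies at a prime other than $5$. Taking $\nu$ odd or even, we obtain in each even weight infinitely many non-CM newforms whose symmetric cube has analytic rank zero, and infinitely many for which it has analytic rank exactly one.

The central values are non-negative by a theorem of Lapid and Rallis \cite{LR} (and by \cite{Gu} for CM forms). Hence \eqref{omega} and \eqref{thm0} also give the Lindel\"of hypothesis on average.

\begin{cor}
For fixed even $k$ and cube-full $q \equiv 5 \pmod 6$ one has
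\begin{displaymath}
\sum_{f \in \mathcal{F}_k(q)} |L(1/2, \sym^3 f)| = q^{1+o(1)}.
\end{displaymath}
\end{cor}

Let us indicate the source of the saving. The Petersson formula leads to Kloosterman sums $S(n^3, 1, qr)$ with $n \asymp q$ and $r \asymp q^{1/2}$. Weil's bound estimates their contribution by $q^{1/4}$. Poisson summation in $n$, with square-root cancellation in all complete sums, gives $q^{\varepsilon}$, which just fails to separate them from the main term. The dual variable $h$ has size $q^{1/2}$, far too short for a general treatment modulo $qr$. However, the complete sum modulo $q$ is a pure cubic phase $e(\overline{27r}\,h^3/q)$, and the complete sum modulo $r$ satisfies a transformation formula that releases the complementary phase $e(\overline{27q}\,h^3/r)$. Up to a factor of period $27$, their product is the slowly varying function $e(h^3/(27qr))$. The level has thereby disappeared from the modulus, and a second application of Poisson summation saves $r^{1/2}$.

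This is a non-archimedean counterpart of the argument of Huang and S\"odergren \cite{HS}, to whom the idea of merging the cubic phase with the complete sum is due. In their setting the phase comes from a stationary point of the Bessel transform. Two difficulties are specific to the level aspect. The removal of oldforms introduces levels as small as $q^{2/3}$. Moreover, in weight two the Bessel function decays so slowly that the argument above breaks down when $r$ is near $q$. There we use the $q$-analogue of van der Corput's method \cite{HB} together with Deligne's bounds.

The restriction to cube-full levels is a real limitation of the method. For prime level $q$ the conductor is $q^3$ and the sum modulo $q$ is no longer a pure phase, and we have nothing to say about that case.\\

Throughout, implied constants may depend on $k$ and $\varepsilon$. We write $A \lle B$ if $A \ll q^{\varepsilon} B$ for every $\varepsilon > 0$. The Kloosterman sum is $S(m, n, c) = \sum^{\ast}_{a \, (c)} e((ma + n\bar{a})/c)$, and we use Weil's bound in the form $|S(m, n, c)| \leq \tau(c) c^{1/2}$ for $(n, c) = 1$, see \cite[Corollary 11.12]{IK}.

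\section{Reduction to sums of Kloosterman sums}\label{ReductionSection}

Let $f$ be a newform of weight $k$ and trivial character whose level divides $q$. By Kim and Shahidi \cite{KS}, $\sym^3 f$ is an automorphic representation of $\mathrm{GL}_4$, compatible with the local Langlands correspondence at every place. It is cuspidal unless $f$ has complex multiplication, in which case $L(s, \sym^3 f)$ is the product of the $L$-functions of two newforms of trivial character and weights $k$ and $3k-2$. In both cases, if $\mathfrak{q}$ is the conductor, then $\Lambda(s) = \mathfrak{q}^{s/2} \gamma(s) L(s, \sym^3 f)$ is entire and
\begin{displaymath}
\Lambda(s) = - \Bigl(\prod_{p \mid q} \epsilon_p \Bigr) \Lambda(1-s).
\end{displaymath}
Here $-1 = i^{k} i^{3k-2}$ is the archimedean root number. We need the following local information, whose proof is deferred to Section~\ref{LocalSection}.

\begin{lemma}\label{LocalLemma}
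Let $p \geq 5$, and let $p^{\nu}$ be the exact power of $p$ in the level of $f$. If $\nu \leq 2$, then the exponent of $p$ in $\mathfrak{q}$ is at most $4$. If $\nu \geq 3$, then this exponent is $2\nu$, the Euler factor of $L(s, \sym^3 f)$ at $p$ is $1$, and $\epsilon_p = (\frac{-3}{p})^{\nu}$.
\end{lemma}

For $f \in \mathcal{F}_k(q)$ we conclude that $\mathfrak{q} = q^2$ and that the root number is $-(\frac{q}{3}) = (-1)^{\kappa}$, where $\kappa = 0$ if $q \equiv 2 \pmod 3$ and $\kappa = 1$ if $q \equiv 1 \pmod 3$.

Next we express the Dirichlet series in terms of Hecke eigenvalues. For $p \nmid q$, its coefficient at $p^a$ is the trace of the Satake class of $f$ on $\sym^a(\sym^3 \mathbb{C}^2)$. The multiplicity of $\sym^b \mathbb{C}^2$ in this representation is the number of independent covariants of degree $a$ and order $b$ of a binary cubic form $F$. By classical invariant theory, a basis of the covariants is given by the monomials in $F$, its Hessian, its discriminant and its cubic covariant in which the last occurs at most once. These four have degree and order $(1,3)$, $(2,2)$, $(4,0)$ and $(3,3)$. Every square-full number is uniquely a square times the cube of a square-free number, so
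\begin{equation}\label{series}
L_q(s, \sym^3 f) = \sum_{\ell, n, g} \frac{\lambda_f(\ell n^3)}{(\ell n g^4)^s}, \qquad \Re s > 1.
\end{equation}
Here and below $\ell, n, g$ run over positive integers coprime to $q$, and \emph{$\ell$ is square-full} ($\ell = 1$ included).

Integrating $\Lambda(1/2+u) u^{-\kappa - 1}$ and using the functional equation, we obtain for $f \in \mathcal{F}_k(q)$ that
\begin{equation}\label{afe}
L^{(\kappa)}(1/2, \sym^3 f) = 2 \sum_{\ell, n, g} \frac{\lambda_f(\ell n^3)}{(\ell n g^4)^{1/2}} V\Bigl(\frac{\ell n g^4}{q}\Bigr), \quad V(y) = \int_{(2)} \frac{\gamma(1/2+u)}{\gamma(1/2)} \frac{y^{-u}}{u^{\kappa+1}} \frac{du}{2\pi i}.
\end{equation}
We have $y^j V^{(j)}(y) \ll_{j, A} y^{-\varepsilon} (1+y)^{-A}$ for all $j, A \geq 0$.

For $Q \mid q$ and $(m, q) = 1$ put
\begin{displaymath}
\Delta_Q(m) = \mathbf{1}_{m=1} + 2\pi i^{-k} \sum_{Q \mid c} \frac{S(m, 1, c)}{c} J_{k-1}\Bigl(\frac{4\pi \sqrt{m}}{c}\Bigr).
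\end{displaymath}
The Petersson formula \cite[Proposition 14.5]{IK}, applied with a basis adapted to the Atkin--Lehner decomposition, states that
\begin{equation}\label{petersson}
\Delta_Q(m) = \sum_{f} \omega_{f, Q} \lambda_f(m), \qquad \omega_{f, Q} \geq 0, \qquad \sum_f \omega_{f, Q} = \Delta_Q(1) \ll 1,
\end{equation}
where $f$ runs over the newforms of level dividing $Q$. For cube-full $q$, Nelson \cite{Ne} showed (see \cite{Ro} for prime powers) that the newforms of exact level $q$ are isolated by
\begin{equation}\label{newforms}
\sum_{f \in \mathcal{F}_k(q)} \omega_f \lambda_f(m) = \sum_{d \mid q} \frac{\mu(d)}{d} \Delta_{q/d}(m), \qquad (m, q) = 1.
\end{equation}

We average \eqref{afe} by means of \eqref{newforms}. The terms $\mathbf{1}_{m=1}$ contribute
\begin{displaymath}
2 \frac{\phi(q)}{q} \int_{(2)} \zeta_q(2+4u) \frac{\gamma(1/2+u)}{\gamma(1/2)} \frac{q^u}{u^{\kappa+1}} \frac{du}{2\pi i}.
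\end{displaymath}
Moving the contour to $\Re u = -1/4 + \varepsilon$, we find the main terms in \eqref{thm0} and \eqref{thm1} with an error $\lle q^{-1/4}$.

In the remaining terms we use a smooth partition of unity to write $V(x/q) = \sum_M V_M(x)$ for $x \geq 1$. Here $M = 1, 2, 4, \ldots$, the function $V_M$ is supported in $[M/2, 2M]$, and $x^j V_M^{(j)}(x) \lle (1 + M/q)^{-A}$. Fix a square-free $d \mid q$ and put $Q = q/d$. Then $Q$ is square-full, it has the same prime factors as $q$, and $Q \geq q^{2/3}$. Theorem~\ref{MainTheorem} will follow once we have shown that
\begin{equation}\label{claim}
\mathcal{E}(d, M) := \frac{1}{d} \sum_{\ell, n, g} \frac{V_M(\ell n g^4)}{(\ell n g^4)^{1/2}} \bigl( \Delta_Q(\ell n^3) - \mathbf{1}_{\ell n = 1} \bigr) \lle q^{-\delta}
\end{equation}
for $M \lle q$. Indeed, the terms with $M > q^{1+\varepsilon}$ are negligible, since $\Delta_Q(m) \ll m^{\varepsilon}$ by \eqref{petersson} and Deligne's bound.

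Given $\ell$ and $g$, we write $N = M/(\ell g^4)$, so that $N \geq 1/2$ and $\ell N \leq M \lle q$. For $c = QR$ with $R \in \mathbb{N}$ we define
\begin{displaymath}
T(c) = \sum_{n \in \mathbb{Z}} S(\ell n^3, 1, c) w(n), \qquad w(x) = \Bigl(\frac{N}{x}\Bigr)^{1/2} V_M(\ell g^4 x) J_{k-1}\Bigl(\frac{4\pi \sqrt{\ell x^3}}{c}\Bigr).
\end{displaymath}
No coprimality condition on $n$ is needed, because $S(m, 1, c) = 0$ if $p \mid m$ and $p^2 \mid c$. The function $w$ is supported in $[N/2, 2N]$, and the usual bounds for Bessel functions give
\begin{equation}\label{wbound}
x^j w^{(j)}(x) \lle Y (1+Z)^j, \qquad Z := \frac{(\ell N^3)^{1/2}}{c}, \qquad Y := \min(Z^{k-1}, Z^{-1/2}).
\end{equation}
With this notation we have
\begin{equation}\label{EtoT}
\mathcal{E}(d, M) \ll \sum_{\ell g^4 \leq 2M} \frac{1}{\ell^{1/2} g^2} \sum_{R \geq 1} \frac{1}{R} \cdot \frac{|T(QR)|}{q N^{1/2}}.
\end{equation}
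Weil's bound gives
\begin{equation}\label{weil}
T(c) \lle N Y c^{1/2 + \varepsilon},
\end{equation}
and since $Y \leq Z$, we may discard the terms with $R > q^{10}$.

Finally, we factor the modulus into pairwise coprime parts as
\begin{equation}\label{factor}
c = c_0 c_1 r, \qquad c_0 = (c, (6\ell)^{\infty}), \qquad c_1 \text{ square-full}, \qquad r \text{ square-free}.
\end{equation}
Then $Q \mid c_1$, and we put $\xi = c_0 (c_1/Q)^{1/2} = (c_0 R/r)^{1/2} \geq 1$. This factor is harmless on average. Indeed, $\xi/R = (c_1/Q)^{-1/2} r^{-1}$, there are $\lle 1$ possible values of $c_0$, and $c_1/Q$ is a divisor of $q^{\infty}$ times a square-full number. Since the sum of $\ell^{-1/2}$ over square-full $\ell \leq x$ is $O(\log 2x)$, we get $\sum_{R \leq q^{10}} \xi/R \lle 1$. By \eqref{EtoT}, the bound \eqref{claim} therefore holds for a given pair $(d, M)$ provided that
\begin{equation}\label{target}
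\frac{T(c)}{q N^{1/2}} \lle \xi q^{-\delta}
\end{equation}
for all $\ell$, $g$ and $R \leq q^{10}$.

\section{Complete exponential sums}\label{SumsSection}

This section contains the two facts about the function $n \mapsto S(n^3, 1, c)$ on which our estimates rest. The first describes its Fourier transform. For prime moduli it is a finite field version of Kummer's transformation of the confluent hypergeometric function, for which we claim no novelty; we include an elementary proof.

\begin{lemma}\label{KummerLemma}
Let $p \geq 5$ be prime, let $\psi$ be a primitive additive character modulo $p^{\alpha}$, and put
\begin{displaymath}
\mathcal{C}_{\psi}(h) = \sumstar_{a \, (p^{\alpha})} \sum_{n \, (p^{\alpha})} \psi(a n^3 + \bar{a} + hn).
\end{displaymath}
Then
\begin{displaymath}
\mathcal{C}_{\psi}(h) = \Bigl(\frac{-3}{p}\Bigr)^{\alpha} \psi(\overline{27} h^3) \times \begin{cases} \mathcal{C}_{\psi}(-h), & \alpha = 1, \\ p^{\alpha} \mathbf{1}_{p \nmid h}, & \alpha \geq 2. \end{cases}
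\end{displaymath}
\end{lemma}

\begin{proof}
For $\alpha \geq 2$ we use stationary phase \cite[Lemmas 12.2 and 12.3]{IK}. The critical points are given by $n^3 = \bar{a}^2$ and $3an^2 = -h$. There are none if $p \mid h$. Otherwise there is exactly one, namely $n = h^2/9$, $\bar{a} = -h^3/27$. The value of the phase at this point is $h^3/27$, and the Hessian determinant is the unit $12 n \bar{a}^2 - 9n^4 = 3n^4$. The associated binary quadratic Gau{\ss} sum is $(\frac{-3}{p})^{\alpha} p^{\alpha}$, as required.

Now let $\alpha = 1$. Let $\chi$ be the Legendre symbol and $\mathfrak{g} = \sum_x \psi(x^2)$, so that $\mathfrak{g}^2 = \chi(-1) p$. The substitution $\bar{a} = x$, $n = xy$ turns the phase into $y^3 x^2 + (1 + hy)x$. We add and subtract the terms with $x = 0$, evaluate the sum over $x$ (which vanishes for $y = 0$), and put $z = 1/y$. With $P_h(z) = z(z+h)^2$ this gives
\begin{equation}\label{Fh}
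\mathcal{C}_{\psi}(h) = \mathfrak{g} \sum_{z} \chi(z) \psi\Bigl(-\frac{P_h(z)}{4}\Bigr) - p = \mathfrak{g} \sum_{v} F_h(v) \psi\Bigl(-\frac{v}{4}\Bigr),
\end{equation}
where
\begin{displaymath}
F_h(v) = \sum_{z : P_h(z) = v} \chi(z) - \chi(v).
\end{displaymath}
Put $v' = v + 4h^3/27$. By \eqref{Fh}, it suffices to show that
\begin{equation}\label{Fidentity}
F_h(v) = \chi(-3) F_{-h}(v').
\end{equation}
Since $P_h(z) + 4h^3/27 = P_{-h}(z + 4h/3)$, the equations $P_h(z) = v$ and $P_{-h}(z) = v'$ have the same number of solutions, say $1 + \rho$. If $v \neq 0$, each solution of the first has $\chi(z) = \chi(v)$, so that $F_h(v) = \rho \chi(v)$. Similarly $F_{-h}(v') = \rho \chi(v')$ if $v' \neq 0$.

The cubic $P_h(z) - v$ has discriminant $-27 v v'$. If this is a non-zero square, then $\chi(v) = \chi(-3v')$. If it is a non-square, then the cubic has exactly one root and $\rho = 0$. In both cases \eqref{Fidentity} follows. If $v = 0$ and $h \neq 0$, then $\rho = 1$ and both sides of \eqref{Fidentity} equal $\chi(-h)$. The case $v' = 0$, $h \neq 0$ is symmetric, and for $v = h = 0$ both sides vanish.
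\end{proof}

The second fact is needed only in weight two.

\begin{lemma}\label{CorrelationLemma}
Let $p \geq 5$ be prime and $p \nmid \lambda$. For all integers $b$ and $v$ one has
\begin{displaymath}
\sum_{n \, (p)} S(\lambda n^3, 1, p)\, S(\lambda (n+b)^3, 1, p)\, e\Bigl(\frac{vn}{p}\Bigr) \ll p^{3/2} (b, p)^{1/2}
\end{displaymath}
with an absolute implied constant.
\end{lemma}

\begin{proof}
If $p \mid b$, this is Weil's bound. Suppose that $p \nmid b$. The Kloosterman sheaf is lisse of rank two and pure of weight one on $\mathbb{G}_m$. It has non-trivial unipotent monodromy at $0$, Swan conductor one at $\infty$, and geometric monodromy group $\mathrm{SL}_2$; see \cite[Chapters 4, 7 and 11]{Ka}. Its pullback $\mathcal{A}$ under $n \mapsto \lambda n^3$ is therefore geometrically irreducible and ramified at $0$.

Let $\mathcal{B}$ be the translate of $\mathcal{A}$ by $b$, tensored with the Artin--Schreier sheaf of $e(vn/p)$. Then $\mathcal{B}$ is geometrically irreducible and lisse at $0$, so it is not geometrically isomorphic to the dual of $\mathcal{A}$. Hence $H_c^2(\mathcal{A} \otimes \mathcal{B}) = 0$ on $\mathbb{A}^1 \setminus \{0, -b\}$. The dimension of $H^1_c$ is bounded absolutely by the Grothendieck--Ogg--Shafarevich formula, and its weights are at most $3$ by Deligne's theorem \cite{De}. The two omitted points contribute $O(p^{1/2})$.
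\end{proof}

\section{Application of the Poisson formula}\label{PoissonSection}

In this section we prove that
\begin{equation}\label{poissonbound}
T(c) \lle \xi z\, (\ell R)^{1/2} (N + Q), \qquad z := \min(1, Z^{k-2}),
\end{equation}
and deduce \eqref{target} for $k \geq 4$. In the typical range $\ell = 1$, $N \asymp Q$, $Z \asymp 1$, the estimate \eqref{poissonbound} improves on \eqref{weil} by a factor $N^{1/2}$.

By Poisson summation,
\begin{equation}\label{firstpoisson}
T(c) = \frac{1}{c} \sum_{h \in \mathbb{Z}} \mathcal{C}(h)\, \widehat{w}\Bigl(\frac{h}{c}\Bigr), \qquad \mathcal{C}(h) = \sumstar_{a \, (c)} \sum_{n \, (c)} e\Bigl(\frac{\ell a n^3 + \bar{a} + hn}{c}\Bigr).
\end{equation}
We split $\mathcal{C}(h)$ by the Chinese Remainder Theorem into a factor $\mathcal{C}_0(h)$ modulo $c_0$ and one factor for each $p^{\alpha} \,\|\, c_1 r$. After the substitution $(a, n) \mapsto (\ell a, \bar{\ell} n)$, the factor modulo $p^{\alpha}$ is $\mathcal{C}_{\psi}(h)$ with $\psi(x) = e(\overline{\ell c p^{-\alpha}}\, x/p^{\alpha})$. The product of the phases $\psi(\overline{27} h^3)$ in Lemma~\ref{KummerLemma} is
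\begin{displaymath}
e\Bigl(\frac{\overline{27 \ell c_0}\, h^3}{c_1 r}\Bigr) = e\Bigl(-\frac{\overline{c_1 r}\, h^3}{27 \ell c_0}\Bigr)\, e\Bigl(\frac{h^3}{27 \ell c}\Bigr).
\end{displaymath}
Consequently
\begin{equation}\label{threefactors}
T(c) = \pm \sum_{h \in \mathbb{Z}} P(h) K(h) G(h),
\end{equation}
where
\begin{gather*}
P(h) = \mathbf{1}_{(h, c_1) = 1} \frac{\mathcal{C}_0(h)}{c_0}\, e\Bigl(-\frac{\overline{c_1 r}\, h^3}{27 \ell c_0}\Bigr), \qquad K(h) = \prod_{p \mid r} \frac{\mathcal{C}_{\psi}(-h)}{p},\\
G(y) = \widehat{w}\Bigl(\frac{y}{c}\Bigr)\, e\Bigl(\frac{y^3}{27 \ell c}\Bigr).
\end{gather*}

We expand $P$ and $K$ into additive characters. By Parseval's identity and Weil's bound, $\mathcal{C}_0/c_0$ has mean square at most $\tau(c_0)^2$. The product of the last two factors of $P$ has period $27 \ell c_0$, so by the Cauchy--Schwarz inequality the absolute values of its Fourier coefficients have sum $\lle (\ell c_0)^{1/2}$. For $\mathbf{1}_{(h, c_1) = 1}$ the corresponding sum is at most $\tau(c_1)$ by M\"obius inversion. Thus $P(h)$ is a linear combination of exponentials $e(\beta h)$ with coefficients of total size $\lle (\ell c_0)^{1/2}$.

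By the definition of $\mathcal{C}_{\psi}$ and Weil's bound, $K(h)$ is a linear combination of the $e(nh/r)$, $n \bmod r$, with each coefficient $\lle r^{-1/2}$. A second application of Poisson summation in \eqref{threefactors} now gives
\begin{equation}\label{secondpoisson}
T(c) \lle \Bigl(\frac{\ell c_0}{r}\Bigr)^{1/2} \sup_{\beta \in \mathbb{R}} \sum_{n \in \mathbb{Z}} \Bigl| \widehat{G}\Bigl(\beta + \frac{n}{r}\Bigr) \Bigr|.
\end{equation}

To estimate the last sum we need only the essential supports of $G$ and $\widehat{G}$. Put
\begin{displaymath}
H = \frac{(1+Z)c}{N}, \qquad X = \frac{N}{c} + \frac{H^2}{\ell c} \asymp \frac{N}{c} \Bigl(1 + \frac{1}{Z}\Bigr)^2,
\end{displaymath}
and note that $HX \geq 1$. By \eqref{wbound} and integration by parts, the $j$-th derivative of $y \mapsto \widehat{w}(y/c)$ is $\lle NY (N/c)^j (1 + |y|/H)^{-A}$. For $j \geq 1$, the $j$-th derivative of $y^3/(27\ell c)$ is $\ll X^j (1 + |y|/H)^2$. It follows that
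\begin{displaymath}
G^{(j)}(y) \lle NY X^j \Bigl(1 + \frac{|y|}{H}\Bigr)^{-A}, \qquad \widehat{G}(x) \lle NYH \Bigl(1 + \frac{|x|}{X}\Bigr)^{-A}
\end{displaymath}
for all fixed $j$ and $A$. Hence, up to negligible errors, $G$ is supported on $|y| \leq q^{\varepsilon} H$, and the sum in \eqref{secondpoisson} has $\lle 1 + rX$ terms. By Parseval's identity,
\begin{displaymath}
\sum_{n} \Bigl| \widehat{G}\Bigl(\beta + \frac{n}{r}\Bigr) \Bigr|^2 = r \int_0^r \Bigl| \sum_{m} G(y + mr) e(-\beta m r) \Bigr|^2 dy \lle (r + H)\, c N Y^2,
\end{displaymath}
where we used $\| G \|_2^2 = c \| w \|_2^2 \lle cNY^2$. The Cauchy--Schwarz inequality in \eqref{secondpoisson} yields
\begin{displaymath}
|T(c)|^2 \lle \ell c_0 c N Y^2 (1 + rX) \Bigl(1 + \frac{H}{r}\Bigr) \ll \ell c_0 c N Y^2 \Bigl( rX + HX + \frac{H}{r} \Bigr).
\end{displaymath}
Both for $Z \geq 1$ and for $Z \leq 1$ one has $Y^2 X \ll z^2 N/c$, $Y^2 HX \ll z^2$ and $Y^2 H \ll z^2 c/N$. Therefore
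\begin{displaymath}
T(c) \lle z (\ell c_0)^{1/2} \bigl( N r^{1/2} + c r^{-1/2} \bigr).
\end{displaymath}
Since $r \leq R$, $c = QR$ and $\xi = (c_0 R/r)^{1/2}$, this proves \eqref{poissonbound}.\\

Suppose now that $k \geq 4$, or that $k = 2$ and $Z \geq 1$. Then $z \leq Z^{1/2}$, so that $z R^{1/2} \leq (\ell N^3)^{1/4} Q^{-1/2}$. Using $\ell N \lle q$ and $q^{2/3} \leq Q \leq q$, we obtain from \eqref{poissonbound} that
\begin{displaymath}
\frac{T(c)}{q N^{1/2}} \lle \xi \Bigl( \frac{\ell^{3/4} N^{5/4}}{q Q^{1/2}} + \frac{\ell^{3/4} N^{1/4} Q^{1/2}}{q} \Bigr) \lle \xi \bigl( q^{-1/12} + \ell^{1/2} q^{-1/4} \bigr).
\end{displaymath}
On the other hand, \eqref{weil} and $Y \leq Z^{1/2}$ give
\begin{displaymath}
\frac{T(c)}{q N^{1/2}} \lle \frac{\ell^{1/4} N^{5/4}}{q} \lle \frac{q^{1/4}}{\ell}.
\end{displaymath}
We use the first bound if $\ell \leq q^{1/3}$ and the second otherwise. This gives \eqref{target} with exponent $1/12$, and proves Theorem~\ref{MainTheorem} for $k \geq 4$.

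\section{The case of weight two}\label{WeightTwoSection}

Let $k = 2$ and $\delta = 1/66$. We first dispose of large $d$ on the spectral side. As $Q$ is square-full, Lemma~\ref{LocalLemma} shows that $\sym^3 f$ has conductor at most $Q^2$ for every $f$ in \eqref{petersson}. Its local parameters are bounded by $1$ in absolute value, so the convexity bound gives $L_q(iy, \sym^3 f) \lle Q (1 + |y|)^3$ for real $y$. We insert \eqref{petersson} into \eqref{claim}, apply Mellin inversion to $V_M$, use \eqref{series}, and move the contour to this line. Estimating the terms $\mathbf{1}_{\ell n = 1}$ trivially, we obtain
\begin{displaymath}
\mathcal{E}(d, M) \lle \frac{Q}{d M^{1/2}} + \frac{1}{d M^{1/4}}.
\end{displaymath}
This proves \eqref{claim} if $d^2 M^{1/2} \geq q^{1+\delta}$. We may thus assume the opposite inequality, which together with $M \lle q$ implies
\begin{equation}\label{smalld}
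d^{1/2} M^{5/4} \lle q^{11/8 + \delta/4}.
\end{equation}

It remains to prove \eqref{target} under this assumption. By the previous section we may suppose that $Z \leq 1$, so that $Y = Z$. Since $N + Q \lle q$, the bound \eqref{poissonbound} gives $T(c)/(qN^{1/2}) \lle \xi (\ell R/N)^{1/2}$. This is sufficient unless
\begin{equation}\label{largeR}
R \geq q^{-2\delta} N/\ell.
\end{equation}

In the range \eqref{largeR} we use differencing. Choose an integer $t$ with
\begin{displaymath}
t^2 \mid Q, \qquad q^{1/6} \leq t \leq q^{1/3}.
\end{displaymath}
To see that $t$ exists, let $q_{\ast} = \prod_{p^{\nu} \| q} p^{\lfloor (\nu-1)/2 \rfloor}$. Then $q_{\ast}^2 \mid Q$ and $q_{\ast} \geq q^{1/4}$, and the prime factors of $q_{\ast}$ are at most $q^{1/3}$. If one of them is at least $q^{1/6}$, we take it for $t$. Otherwise we multiply them together, with multiplicity, until the product first reaches $q^{1/6}$. We claim that
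\begin{equation}\label{vdc}
T(c) \lle N Z c^{1/2} \Bigl( \Bigl(\frac{c_0 c_1}{tN}\Bigr)^{1/2} + \frac{t^{1/4}}{r^{1/4}} + \frac{(tr)^{1/4}}{N^{1/2}} \Bigr).
\end{equation}
Put $D = c_0 c_1/t$. If $D > N$, then \eqref{vdc} follows from \eqref{weil}, so we assume that $J := \lfloor N/D \rfloor \geq 1$.

According to \eqref{factor}, we write $S(\ell n^3, 1, c) = S_0(n) S_1(n) S_2(n)$ as a product of Kloosterman sums to the moduli $c_0$, $c_1$ and $r$. For a certain unit $u$ we have $S_1(n) = \sum^{\ast}_{b \, (t)} S_1(n; b)$, where
\begin{displaymath}
S_1(n; b) = \sumstar_{\substack{a \, (c_1)\\ a \equiv b \, (t)}} e\Bigl(\frac{u(\ell a n^3 + \bar{a})}{c_1}\Bigr).
\end{displaymath}
The modulus $c_1$ is odd and square-full, and $t^2 \mid c_1$. By stationary phase, $S_1(n; b) \lle c_1^{1/2}$, and this sum vanishes unless $\ell n^3 b^2 \equiv 1 \pmod t$. For each class $n \bmod t$ we enumerate the solutions of this congruence as $b_1(n), b_2(n), \ldots$; there are at most $\tau(t)$ of them. We put $S_{1, i}(n) = S_1(n; b_i(n))$, or $S_{1,i}(n) = 0$ if there are fewer than $i$ solutions. Since $t \mid D$ and $c_1 \mid D^2$, we have
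\begin{displaymath}
S_{1, i}(n + jD) = S_{1, i}(n)\, e\Bigl(\frac{j \alpha_i(n)}{t}\Bigr), \qquad \alpha_i(n) = 3 u \ell c_0 n^2 b_i(n),
\end{displaymath}
for all $j \in \mathbb{Z}$. The function $\alpha_i$, taken to be $0$ where $b_i$ is undefined, has period $t$. Moreover $S_0(n + jD) = S_0(n)$.

Let $T_i$ be the contribution of $S_{1, i}$ to $T(c)$. We replace $n$ by $n + jD$, average over $1 \leq j \leq J$, and apply the Cauchy--Schwarz inequality to the sum over $n$, which has length $O(N)$. This gives
\begin{displaymath}
|T_i|^2 \lle \frac{N c_0 c_1}{J^2} \sum_{j, j' \leq J} |W(j, j')|,
\end{displaymath}
where
\begin{displaymath}
W(j, j') = \sum_{n} e\Bigl(\frac{(j - j') \alpha_i(n)}{t}\Bigr) S_2(n + jD) S_2(n + j'D)\, w(n + jD) \overline{w(n + j'D)}.
\end{displaymath}
By Weil's bound, $W(j, j) \lle N r Z^2$. For $j \neq j'$ we expand the first factor into additive characters modulo $t$, whose coefficients have total size at most $t^{1/2}$. We remove the weights by partial summation, using \eqref{wbound} with $Z \leq 1$, and complete the sum modulo $r$. Since $r$ is square-free and coprime to $6 \ell D$, Lemma~\ref{CorrelationLemma} gives
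\begin{displaymath}
W(j, j') \lle Z^2 t^{1/2} \Bigl(\frac{N}{r} + 1\Bigr) r^{3/2} (j - j', r)^{1/2}.
\end{displaymath}
The greatest common divisor is $\lle 1$ on average over $j \neq j'$. Hence
\begin{displaymath}
|T_i|^2 \lle N^2 Z^2 c \Bigl( \frac{1}{J} + \frac{t^{1/2}}{r^{1/2}} + \frac{(tr)^{1/2}}{N} \Bigr),
\end{displaymath}
and \eqref{vdc} follows.

We have $Z c^{1/2} = (\ell N^3/(QR))^{1/2}$, $c_0 c_1 \leq \xi^2 Q$ and $R/\xi^2 \leq r \leq R$. Therefore \eqref{vdc} implies
\begin{displaymath}
\frac{T(c)}{q N^{1/2}} \lle \xi \Bigl( \frac{\ell^{1/2} N^{3/2}}{q (tR)^{1/2}} + \frac{t^{1/4} \ell^{1/2} N^2}{q Q^{1/2} R^{3/4}} + \frac{t^{1/4} \ell^{1/2} N^{3/2}}{q Q^{1/2} R^{1/4}} \Bigr).
\end{displaymath}
We insert \eqref{largeR} and $\ell N \leq M$, and then \eqref{smalld} and the bounds for $t$, getting
\begin{displaymath}
\frac{T(c)}{q N^{1/2}} \lle \xi \Bigl( \frac{M q^{\delta}}{q t^{1/2}} + \frac{t^{1/4} d^{1/2} M^{5/4} q^{3\delta/2}}{q^{3/2}} \Bigr) \lle \xi \bigl( q^{-1/12 + \delta} + q^{-1/24 + 7\delta/4} \bigr).
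\end{displaymath}
For $\delta = 1/66$ the right-hand side is $\ll \xi q^{-\delta}$. This establishes \eqref{target}, and with it Theorem~\ref{MainTheorem} in the remaining case.

\section{Proof of Lemma~\ref{LocalLemma}}\label{LocalSection}

Related computations of conductors and root numbers can be found in \cite{BMM} and \cite[Appendix A]{CFS}. We give the short argument in the form needed here, and refer to \cite{Ta} for the standard properties of local constants.

Let $\sigma$ be the Weil--Deligne representation of $f$ at $p$. It has determinant one and conductor exponent $\nu$. As $p$ is odd, there are three possibilities: $\sigma$ is the twist of a special representation by a character of order at most two, or $\sigma = \chi \oplus \chi^{-1}$, or $\sigma = \Ind \theta$. In the last case $\theta$ is a character of $E^{\times}$ for a quadratic extension $E/\mathbb{Q}_p$, and its restriction to $\mathbb{Q}_p^{\times}$ is the quadratic character $\eta$ of $E$. We write $a(\cdot)$ for conductor exponents.

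If $\sigma$ is tame, then $\nu \leq 2$. In this case $\sym^3 \sigma$ is tame as well, so its conductor exponent is at most its dimension $4$. If $\sigma$ is wild, then we are in one of the last two cases with $a(\chi) \geq 2$ or $a(\theta) \geq 2$, and $\nu \geq 3$. Since $\theta$ is trivial on norms, its Galois conjugate is $\theta^{-1}$. Thus
\begin{displaymath}
\sym^3 \sigma = (\chi^3 \oplus \chi^{-3}) \oplus \sigma \qquad \text{or} \qquad \sym^3 \sigma = \Ind \theta^3 \oplus \sigma.
\end{displaymath}
As $p \neq 3$, cubing is an automorphism of each higher unit group, so $a(\chi^3) = a(\chi)$ and $a(\theta^3) = a(\theta)$. It follows that $\sym^3 \sigma$ has no inertial invariants and has conductor exponent $2\nu$.

We turn to the root number. In the principal series case $\nu$ is even and $\epsilon_p = \chi^3(-1) \chi(-1) = 1$. In the induced case both summands have determinant one, so their root numbers are $\pm 1$, and their product equals their quotient. By inductivity in degree zero,
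\begin{equation}\label{quotient}
\epsilon_p = \epsilon(\theta^3, \psi_E)/\epsilon(\theta, \psi_E),
\end{equation}
where $\psi_E$ is a non-trivial additive character of $\mathbb{Q}_p$ composed with the trace.

Suppose that $E$ is unramified, so that $\nu = 2a(\theta)$ is even. Let $\mu$ be the unramified quadratic character of $E^{\times}$. Then $\theta \mu$ and $(\theta\mu)^3 = \theta^3 \mu$ are trivial on $\mathbb{Q}_p^{\times}$. By the theorem of Fr\"ohlich and Queyrut \cite{FQ}, the root number of such a character is its value at any non-zero element of trace zero. This value is $\pm 1$, so the two root numbers agree. Twisting by $\mu$ changes the numerator and the denominator of \eqref{quotient} by the same sign, since the conductors are equal. Hence $\epsilon_p = 1$.

Suppose finally that $E$ is ramified, with maximal ideal $\mathfrak{p}$. For $j \geq 1$ the group $1 + \mathfrak{p}^{2j}$ is generated by $1 + \mathfrak{p}^{2j+1}$ and $1 + p^j \mathbb{Z}_p$, and $\theta$ is trivial on the latter. Therefore $a = a(\theta)$ is even, and $\nu = a + 1$ is odd. Choose $\beta \in E^{\times}$ such that $\theta(1 + x) = \psi_E(\beta x)$ for $x \in \mathfrak{p}^{a/2}$. Since the conjugate of $\theta$ is $\theta^{-1}$, the negative of the conjugate of $\beta$ has the same property, and after averaging the two we may assume that $\beta$ has trace zero. Evaluating the Gau{\ss} sum of even conductor by stationary phase gives $\epsilon(\theta, \psi_E) = \theta(\beta)^{-1} \psi_E(\beta) = \theta(\beta)^{-1}$. The same formula applies to $\theta^3$ with $3\beta$ in place of $\beta$. As $-\beta^2$ is a norm from $E$, we conclude from \eqref{quotient} that
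\begin{displaymath}
\epsilon_p = \theta(27 \beta^2)^{-1} = \eta(-3) = \Bigl(\frac{-3}{p}\Bigr).
\end{displaymath}
In all three cases $\epsilon_p = (\frac{-3}{p})^{\nu}$, and the lemma is proved.

\end{document}
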